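\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\IP}{\mathbf P}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vf}{\varphi}
\newcommand{\dd}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{subsct}[theorem]{}

\begin{document}
\title{Bounds on leaves of foliations in terms of the height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poincar\'e asked for a bound on the degree of the general leaf of a plane
foliation whose leaves are all algebraic. By Lins Neto's examples, the
degree $m$ of the foliation and the types of its singularities do not
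suffice. This paper gives an arithmetic bound, with no hypothesis on the
singularities or the genus. If the coefficients are algebraic numbers of
absolute Weil height at most $H$, then the general leaf has degree at most
$(2H)^c$, where $c$ depends on $m$ alone and not on the number field. Apart
from the value of $c$, the bound is best possible. A bound of the same form
holds for every algebraic differential equation of first order, and for the
order of a finite monodromy group of a linear equation of any order.
\end{abstract}

\maketitle

\section{Introduction}

If all the solutions of a differential equation are algebraic, how large can
their degree be? Poincar\'e \cite{P} raised this question in 1891 for
foliations of $\IP^2$. A bound on the degree $D$ of the general leaf reduces
the search for a rational first integral to a finite computation.

No bound can depend only on the degree $m$ of the foliation, as the pencils
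$y=\lambda x^n$ show. So the known bounds involve further geometric data.
Cerveau and Lins Neto \cite{CL} bounded the degree of a nodal leaf, and
Carnicer \cite{Ca} that of a leaf avoiding the dicritical singularities.
Esteves and Kleiman \cite{EK} gave bounds involving the regularity of the
singular locus of the leaf and its Tjurina number. Pereira and Svaldi
\cite{PS} bounded $D$ in terms of $m$ and the genus, for nonisotrivial
pencils of genus at least 2. On the other hand, Lins Neto \cite{LN} found
families in which $m$ and the analytic types of the singularities are fixed,
yet $D$ is unbounded.

Very recently, Huang, Liu and Zhang \cite{HLZ} gave an algorithm that decides
whether a foliation of a surface over $\Qb$ has a rational first integral. It
uses a threshold depending on the full reduction of singularities, a torsion
test depending on the number field, and a search through the endomorphisms of
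an abelian variety. Thus $D$ can be computed for each plane foliation. It
remains to say how large $D$ can be in terms of the equation.

The main result of the present paper, Theorem 4.1, answers this question. For
the plane, it asserts that
$$D\le(2H)^{c(m)}$$
whenever the coefficients are algebraic numbers of absolute Weil height at
most $H$. For each $m\ge1$, some power of $H$ is needed; see Remark 4.3. The
number field does not enter. Since there are infinitely many foliations of
given degree and height, even the existence of a bound in terms of $m$ and $H$
appears to be new. It implies, for instance, that a generically nonintegrable
one-parameter family has only finitely many integrable members of bounded
height. The theorem holds on any surface, and so for any equation
$P(x,y,y')=0$. A second result, Theorem 3.3, gives the same kind of bound for
finite monodromy groups of linear equations of any order. These consequences
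are collected in Corollary 4.2.

The proof has a geometric half and an arithmetic half. Section 2 shows that,
as $D$ grows, the foliation acquires a transverse projective connection of
bounded degree. That projective structures should appear in the limit was
conjectured in \cite{PS}. The starting point is the multisection inequality
of \cite{HLZ}: Lemma 2.4 and the Euclidean case of Theorem 2.7 adapt their
argument. That argument loses uniformity when the eigenvalues at the
singularities grow, as they may with $H$. In that case, Lemma 2.6 constructs
an auxiliary differential operator, in the manner of Siegel and Shidlovskii.

Section 3 bounds the degree of an abelian subvariety, or of an isogeny, by the
height of the differential equation that defines it. It uses Bost's formula
for the Faltings height \cite{B1}. It also uses $p$-adic radii of convergence,
as do the algebraicity criteria of the Chudnovskys, Andr\'e and Bost; see
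\cite{B2}. A forerunner is Cohen's theorem \cite{Co} that the torsion points
of a nonsplit additive extension of an elliptic curve have unbounded height.
Section 4 combines the two halves.

The proof is by contradiction, and does not provide a value for $c(m)$. It
concerns foliations with a first integral, as in Poincar\'e's memoir, and does
not treat isolated algebraic leaves.

\section{Bounds on the transverse structure}

\begin{subsct}\emph{Integrable foliations.}
Let $X$ be a smooth projective surface over $\Qb\subset\mathbf C$, and $L$ a
very ample divisor. Let $\F$ be a foliation with finitely many singular
points, $N$ its normal bundle, and $K_\F$ its canonical bundle. For these
notions and the standard facts in this paragraph, see \cite{Br}.

Assume $\F$ is \emph{integrable}, that is, it has a nonconstant rational first
integral. The first integrals form the function field of a smooth projective
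curve $B$. The general fiber of $f\colon X\dashrightarrow B$ is irreducible.
Call it the \emph{general leaf}, and let $D$ be its $L$-degree.

Assume also that no singular point has nilpotent linear part. Then there are
two kinds of singular points, described in suitable analytic coordinates $z,w$
as follows. At a \emph{saddle}, $f$ is regular, and a local parameter of $B$
pulls back to $z^mw^{m'}$. At a \emph{node}, $\F$ is generated by
$qz\dd_z+pw\dd_w$ with $p,q$ coprime positive integers, and $f$ is a function
of $u:=z^p/w^q$.

Blow up over the nodes just enough to make each $u$ a morphism. The result is
a fibration $X'\to B$ whose fibers have normal crossings. The exceptional
curves lying in fibers form chains, and each chain meets the rest of its fiber
in a single point.

Given $b\in B$, let $C_i\subset X$ be the components of the fiber over $b$,
let $m_i$ be their multiplicities, and set $e_i:=L\cdot C_i$. Then
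$D=\sum m_ie_i$. Set $D_b:=\sum e_i$. The graph with a vertex for each $C_i$
and an edge for each saddle on the fiber is connected. Since $df$ vanishes to
order $m_i-1$ along $C_i$, we have Darboux's formula
\begin{equation}
N\cdot L=D\chi(B)-\sum_{b\in B}(D-D_b),\tag{2.1.1}
\end{equation}
where $\chi$ denotes the topological Euler characteristic.

Let $C$ be an irreducible invariant curve with at most normal crossings. For
each branch $\zeta$ of $C$ at a singular point of $\F$, let $\lambda_\zeta$ be
the ratio of the transverse eigenvalue to the tangent eigenvalue. For the
branch $z=0$, it is $-m'/m$ at a saddle and $q/p$ at a node. The index
formulas, including that of Camacho and Sad, give
\begin{equation}
C^2=\sum\lambda_\zeta+2\,\#\mathrm{Sing}(C)\quad\text{and}\quad
N\cdot C=\sum(\lambda_\zeta+1).\tag{2.1.2}
\end{equation}
\end{subsct}

\begin{subsct}\emph{Weights and projective connections.}
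Suppose given weights $\beta_b\in\{1,2,\dots,\infty\}$ for $b\in B$, all but
finitely many equal to 1. Set
$$\chi(\beta):=\chi(B)-\sum(1-1/\beta_b).$$
Two classical facts are needed. First, if $0<|\chi(\beta)|<1/42$, then
$B=\IP^1$, and either at most two weights differ from 1, or those that do are
$2,2,n$ with $n$ finite.

Second, if $\chi(\beta)=0$, then there is a cyclic cover $\widetilde B\to B$
of degree $1$, $2$, $3$, $4$ or $6$, with ramification index $\beta_b$ over
each point of finite weight, and unramified elsewhere. Either $\widetilde B$
is elliptic, or it is a line with a coordinate $g$ such that the points over
those of infinite weight are $g=0,\infty$. Call a nonzero regular 1-form in
the first case, and $dg/g$ in the second, the \emph{invariant form}. Its
twelfth power descends to $B$, and there has order $-12(1-1/\beta_b)$ at $b$.

A \emph{projective connection} on a curve assigns to each nonconstant rational
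function $y$ a rational function $\psi^{(y)}$, subject to the rule
$\psi^{(y)}=\psi^{(t)}\,t_y^2+\{t,y\}$, where $\{t,y\}$ is the Schwarzian
derivative. Suppose $y$ is a local parameter, and $\psi^{(y)}$ has a pole of
order at most 2. Write the coefficient of $y^{-2}$ as $(1-\vartheta^2)/2$, and
call $\pm\vartheta$ the \emph{exponent}. Pulling back with ramification index
$e$ multiplies the exponent by $e$. It turns a pole of order $l\ge3$ into one
of order $e(l-2)+2$.

Now take rational functions $x,y$ on $X$ such that $dx\wedge dy\ne0$ and $\F$
is generated by $\delta:=\dd_x+a\dd_y$ for some rational function $a$. A
\emph{transverse projective connection} is a rational function $\psi$ on $X$
such that
\begin{equation}
\delta\psi+2a_y\psi+a_{yyy}=0.\tag{2.2.1}
\end{equation}
The local analytic solutions are the functions $\psi_0(t)\,t_y^2+\{t,y\}$,
where $t$ is a local first integral. So the notion does not depend on $x,y$,
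and $\psi$ induces a projective connection on a general curve in $X$. Taking
$t\in\Qb(B)$, we see that $\psi_0$ is a rational first integral. Thus $\psi$
is the pullback of a projective connection $\psi_B$ on $B$. The content of
Theorem 2.7 is that $\psi$ can be chosen of bounded degree.
\end{subsct}

\begin{subsct}\emph{Sequences.}
Fix real numbers $h_\nu\ge\log2$ for $\nu=1,2,\dots$, and a nonprincipal
ultrafilter on the set of indices. Limits are taken along the ultrafilter. An
assertion about a sequence is understood to hold for almost all $\nu$, and the
index $\nu$ is usually omitted. Call a sequence of real numbers
\emph{moderate} if its absolute value is at most $\exp(ch_\nu)$ for some
constant $c$.

Let $K$ be the ultrapower of $\Qb$. A variety, sheaf or rational function over
$K$ amounts to a sequence of such objects over $\Qb$ of bounded degree. By
{\L}o\'s's theorem, constructible properties pass between the object and its
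members.

Let $k\subset K$ consist of the sequences whose absolute logarithmic height is
$O(h_\nu)$. By the elementary height inequalities, $k$ is an algebraically
closed field. A sequence of rational numbers lies in $k$ if and only if its
numerators and denominators, in lowest terms, are moderate. Two further
remarks are used repeatedly.
\begin{enumerate}
\item Points whose coordinates are roots of unity are Zariski dense in affine
space, and have logarithmic height $0$. So linear forms can be chosen over $k$
and yet be general for each $\nu$, however the required open condition depends
on $\nu$.
\item A cover of bounded degree of a curve over $k$, branched only over
finitely many $k$-points, is defined over $k$. Indeed, in characteristic $0$,
finite \'etale covers are unaffected by an extension of algebraically closed
fields.
\end{enumerate}

For the rest of this section, let $X$, $L$ and $\F$ be defined over $k$.
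Assume the singularities are \emph{reduced}: no linear part is nilpotent, and
no ratio of eigenvalues lies in $\mathbf Q_{>0}\subset k$. Assume that the
members are integrable, so that \S\,2.1 applies to them, and that
$D\to\infty$. The members may have nodes. However, at a node the sequence
$q/p$ is not constant, so $p$ and $q$ are not both bounded.

The number of saddles is bounded. Hence so is the number of reducible fibers,
and so is the number of their components. An irreducible multiple fiber has
$D-D_b\ge D/2$. So, by (2.1.1), the number of these fibers is bounded, as is
$|\chi(B)|$. Thus the reducible or multiple fibers, and their components, can
be numbered independently of $\nu$. Call a component \emph{light} if its
multiplicity is bounded, and \emph{heavy} if not.

Take $x$ and $y$ over $k$ to be ratios of general sections of $L$. Then, at
the generic point of each of these components, $x$ and $y$ are \'etale
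coordinates, and $\delta$ is regular.
\end{subsct}

\begin{lemma}
Attach real numbers $\vf_i$ to the components $C_i$ of a fiber. Set
$\bar\vf:=\sum m_ie_i\vf_i/D$ and $\kappa:=K_\F\cdot L+L^2$. Then
$$\sum_i m_ie_i(\vf_i-\bar\vf)^2\le\kappa\sum m_im_j(\vf_i-\vf_j)^2,$$
where the second sum has one term for each saddle, with $C_i$ and $C_j$ the
components through it.
\end{lemma}

\begin{proof}
We follow \cite{HLZ}, Sections 2 and 3, where $\vf$ is supported on a single
component. We may assume $\vf$ is nonconstant. Extend $\vf$ to each
exceptional chain by the value on the adjacent component, and set
$Z:=\sum m_i\vf_iC_i$ on $X'$. Since the fiber is orthogonal to each of its
components, $-Z^2$ is the sum on the right, and it is positive.

Take a general $\Gamma\in|L|$. Let $S$ be the minimal resolution of the
normalization of $X'\times_B\Gamma$, and $\Delta\subset S$ the diagonal
section of $S\to\Gamma$. The normal bundle of $\Delta$ is $K_\F^{-1}|\Gamma$.
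This is clear where $f$ is smooth. At a point of $\Gamma$ on a component of
multiplicity $m$, the fiber product has a local equation $z^m=s^m$, and the
branch $z=s$ is smooth over $\Gamma$, with fibers that are leaves. So
$\Delta^2=-K_\F\cdot L$.

Set $A:=L/D-\Delta$ on $S$. Then $A$ is orthogonal to the fibers, and
$$-A^2=K_\F\cdot L+L^2/D\le\kappa.$$
For each of the $e_i$ points $P\in\Gamma\cap C_i$, let $Z_P$ be the part of
the pullback of $Z$ lying over $P$. Since $\Gamma\to B$ has local degree $m_i$
at $P$,
$$Z_P^2=m_iZ^2\quad\text{and}\quad A\cdot Z_P=m_i(\bar\vf-\vf_i).$$
The $Z_P$ are mutually orthogonal. By the Hodge index theorem, the
intersection form is negative semidefinite on the orthogonal complement of a
fiber. So Bessel's inequality gives $\sum_P(A\cdot Z_P)^2/(-Z_P^2)\le-A^2$,
and the assertion follows.
\end{proof}

\begin{lemma}
Assume the fiber over $b$ has a heavy component and $\lim D_b/D>0$. Set
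$M:=\max m_i$ and $\theta_i:=\lim m_i/M$. Then the $C_i$ with $\theta_i>0$
are defined over $K$, and their union has normal crossings. Set
$\Theta:=\sum\theta_iC_i$. Given a branch $\zeta$ of $\Theta$ at a singular
point of $\F$, let $\theta'_\zeta$ be the coefficient of the other branch of
$\Theta$ there, or $0$ if there is none. When $\theta_i>0$, set
$$\gamma_i:=\theta_i\sum\lim\lambda_\zeta\quad\text{and}\quad
\gamma_i':=\sum\theta'_\zeta,$$
with $\zeta$ running over the branches of $C_i$ at nodes. Then:
\begin{enumerate}
\item $\Theta\cdot C_i=\gamma_i+\gamma'_i\ge0$, and $\gamma_i>0$ if
$\gamma'_i>0$;
\item if a branch of $\Theta$ at a node has $\lambda_\zeta=q/p$ in lowest
terms, then $p\to\infty$;
\item $N\cdot\Theta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu D$ be the sum of the $m_ie_i$ over the heavy components. These
components contribute $o(D)$ to $D_b$. Hence there are light components, and
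$\lim(1-\mu)>0$. Apply Lemma 2.4 with $\vf_i=1$ for $C_i$ heavy and $\vf_i=0$
for $C_i$ light. It gives $\mu(1-\mu)D=O(M)$. So $\mu D=O(M)$, and $e_i$ is
bounded whenever $\theta_i>0$. These $C_i$ are therefore defined over $K$.
Their union has normal crossings since it is invariant and the singularities
are reduced.

By (2.1.2), we have
$\Theta\cdot C_i=\sum_\zeta(\theta_i\lambda_\zeta+\theta'_\zeta)$, summed over
all the branches of $C_i$ at singular points. At a saddle joining $C_i$ to
$C_j$, we have $\lambda_\zeta=-m_j/m_i\to-\theta_j/\theta_i$, so the term
tends to $0$. At a node $\lambda_\zeta>0$, so $\lambda_\zeta$ must be bounded.
The formula in (1) follows. If $\theta'_\zeta>0$ at a node, then
$1/\lambda_\zeta$ belongs to the other branch, and is bounded too. Thus (1)
holds. Since $q/p$ is bounded, but $p$ and $q$ are not both bounded, (2)
holds.

By (2.1.2) again,
$N\cdot\Theta=\sum_i\sum_\zeta\theta_i(\lim\lambda_\zeta+1)$. Nodes contribute
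positive terms. A branch at a saddle contributes $\theta_i-\theta_j$. These
terms cancel in pairs if both branches lie in $\Theta$, and are positive
otherwise. The second case occurs, because the graph of the fiber is connected
and has a light vertex. Thus (3) holds.
\end{proof}

\begin{lemma}
Under the hypotheses of Lemma {\rm 2.5}, Equation {\rm(2.2.1)} has a solution
in $K(X)$.
\end{lemma}

\begin{proof}
Write sections of $N$ as $v\dd_y$. Call $v$ \emph{flat} if $\delta v=a_yv$,
that is, if $v\dd_y$ commutes with $\delta$. Fix a large integer $r$, and let
$V$ be the space of operators $P=\sum_{j\le r}P_j\dd_y^j$ with rational
coefficients. Since $[\delta,\dd_y]=-a_y\dd_y$, there is an operator
$\delta P\in V$, of order at most that of $P$, such that
$\delta(Pv)=(\delta P)v$ for every flat $v$. The aim is to find a nonzero
$\delta$-stable subspace of $V$ that does not contain the operator $1$. Below,
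$c_1,c_2,\dots$ are positive constants independent of $r$ and of the large
integer $s$, while $O_r(1)$ may depend on $r$ but not on $s$.

\emph{The supply of operators.} Let $\cD$ be the sheaf of those $P\in V$ that
agree, on flat sections, with a regular differential operator $N\to\cO_X$ of
order at most $r$. It is a torsion-free quotient of the coherent sheaf of all
such operators. Off the singular points, it has a filtration with quotients
$N^{j-1}$ for $0\le j\le r$. So its rank is $r+1$, and its first Chern class
is $(r+1)(r-2)N/2$.

For large $s$, Serre duality gives $H^2(\cD(\lceil s\Theta\rceil))=0$. By
Lemma 2.5(1), we have $\lceil s\Theta\rceil^2\ge s^2\Theta^2-O(1)$. So the
Riemann--Roch theorem and Lemma 2.5(3) give, for $r$ large,
\begin{equation}
h^0\bigl(\cD(\lceil s\Theta\rceil)\bigr)\ge
\tfrac12(r+1)s^2\Theta^2+c_1r^2s-O_r(1).\tag{2.6.1}
\end{equation}

\emph{A flat section.} For each $\nu$, take $\tau\in\Qb(B)$ with a simple zero
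at $b$, and set $v:=\tau/\tau_y$. Thus $v$ is the flat section on which
$d\tau/\tau$ takes the value 1. Its degree need not be bounded. It vanishes to
order 1 along each $C_i$. It is holomorphic near every point of $\Theta$ other
than a node, since there $\tau=z^m$ or $\tau=z^mw^{m'}$.

At a node, choose the coordinates so that a given branch of $\Theta$ is $z=0$.
Then $d\tau/\tau=R(u)\,du/u$ with $R(0)\ne0,\infty$. So, in a suitable local
frame of $N$, we have $v=zw/R(u)$. Hence, along this branch,
\begin{equation}
v=v_0+O(z^p),\quad\text{where }v_0:=zw/R(0)\text{ is flat and holomorphic}.
\tag{2.6.2}
\end{equation}
By Lemma 2.5(2), $p$ exceeds any given constant.

\emph{The conditions.} Fix $S>0$. Let us count the linear conditions on
$P\in H^0(\cD(\lceil s\Theta\rceil))$ for $Pv$ to vanish to order at least
$\lfloor S\theta_i\rfloor$ along each $C_i$ in $\Theta$. Pass from
$\lfloor-s\Theta\rfloor$ to $\lfloor S\Theta\rfloor$ by adding one component
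at a time, through divisors $G=\sigma\Theta+O(1)$ with $\sigma$ increasing
from $-s$ to $S$. There are $O(1)$ steps in each unit interval of $\sigma$.

Suppose $Pv$ already has order at least that of $G$ along each component of
$\Theta$, and $C_i$ is to be added. The leading coefficient of $Pv$ along
$C_i$ is a rational section of $\cO(-G)$ on the normalization of $C_i$. It is
regular away from the nodes, since $v$ is. On a branch $\zeta$ at a node, it
equals the leading coefficient of $Pv_0$, by (2.6.2). Now $Pv_0$ has poles
bounded by $\lceil s\Theta\rceil$. So the leading coefficient has a pole of
order at most $(\sigma+s)\theta'_\zeta+O(1)$. It is therefore a section of a
fixed line bundle of degree
$$-\sigma\,\Theta\cdot C_i+(\sigma+s)\gamma'_i+O(1)
=s\gamma'_i-\sigma\gamma_i+O(1).$$
Thus this step imposes at most $\max(0,s\gamma_i'-\sigma\gamma_i)+O(1)$
conditions.

By Lemma 2.5(1), these maxima add up to $O(s^2)$ whatever $S$ is, and they all
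vanish if $\Theta^2=0$. So the total number of conditions is at most
$c_2(s^2\Theta^2+s+S)$. Compare this number with (2.6.1). If first $r$ and
then $s$ are large, then for almost all $\nu$ there is a nonzero $P$
satisfying the conditions with $S=c_3r^2s$.

\emph{The zero estimate.} Let $U\subset V$ be the span of
$P,\delta P,\delta^2P,\dots$ over the function field. It is $\delta$-stable,
and has a basis $P,\dots,\delta^lP$ with $l\le r$. Suppose $1\in U$, say
$1=\sum_{j\le l}g_j\,\delta^jP$.

The derivation $\delta$ does not lower the order of a function along a
component of $\Theta$, since that component is invariant. Hence the
coefficients of these $\delta^jP$ have poles bounded by
$\lceil s\Theta\rceil+A$, where the divisor $A$ is independent of $s$. By
Cramer's rule, $g_j$ is a quotient of two functions with poles bounded by
$(r+1)(\lceil s\Theta\rceil+A)$. So its polar divisor has degree at most
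$c_4rs+O_r(1)$. Therefore $v=\sum g_j\,\delta^j(Pv)$ vanishes along a
component with $\theta_i=1$ to order at least
$$c_3r^2s-c_4rs-O_r(1).$$
This number exceeds 1 if first $r$ and then $s$ are large, a contradiction.
Fix such $r$ and $s$. Then $P$ and $U$ are defined over $K$, and $1\notin U$.

\emph{The connection.} Let $Q=\dd_y^n+a_1\dd_y^{n-1}+a_2\dd_y^{n-2}+\cdots$ be
the monic element of $U$ of least order. Then $n\ge1$, and $\delta Q$ is a
multiple of $Q$. Rewrite the equation $Qv=0$ in local coordinates $(x,t)$,
where $t$ is a first integral and the unknown is the coefficient of $\dd_t$,
and make it monic. In these coordinates $\delta=\dd_x$. So the new
coefficients depend on $t$ alone. With primes denoting $\dd_y$, set
$$\psi:=\begin{cases}
a_1'-a_1^2/2,&\text{if }n=1;\\[2pt]
\dfrac{12}{n^3-n}\Bigl(a_2-\dfrac{n-1}2\,a_1'-\dfrac{n-1}{2n}\,a_1^2\Bigr),
&\text{if }n\ge2.\end{cases}$$
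For $n=1$, this is the Schwarzian of $\int dy/v$, where $Qv=0$. For $n\ge2$,
it is the classical projective connection of a linear equation, which is
unchanged when the unknown is multiplied by a function \cite{W}, Chapter II.
In both cases, it obeys the transformation rule of \S\,2.2. Hence
$\psi=\psi_0(t)\,t_y^2+\{t,y\}$, and so $\psi$ satisfies (2.2.1).
\end{proof}

\begin{theorem}
In the setting of \S\,{\rm 2.3}, the foliation $\F$ has a transverse
projective connection defined over $k$.
\end{theorem}

\begin{proof}
Equation (2.2.1) is defined over $k$, and $k$ is algebraically closed. So, by
the Nullstellensatz, it suffices to find a solution over $K$. By Lemma 2.6, we
may assume $D_b=o(D)$ for every fiber with a heavy component. Give each such
fiber the weight $\beta_b:=\infty$.

In any other fiber, let $C_1$ be a component with $m_1e_1$ maximal, and set
$\beta_b:=m_1$. For $j\ne1$, apply Lemma 2.4 with $\vf$ equal to $1$ on $C_j$
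and to $0$ elsewhere. It gives
$$m_je_j/2\le m_je_j(1-m_je_j/D)=O(1).$$
Hence $e_j$ is bounded, and $D_b=D/\beta_b+O(1)$. So (2.1.1) becomes
$$D\chi(\beta)+\sum_{\beta_b=\infty}D_b=O(1).$$
The number $\chi(\beta)$ is constant, since it ranges over a finite set. The
sum is $o(D)$, and $D\to\infty$. Hence $\chi(\beta)=0$, and the sum is
bounded.

Pull back the twelfth power of the invariant form from $B$ to $X$. The result
is a rational section $W\,(dy-a\,dx)^{12}$ of $N^{-12}$, with order
$12(m_i/\beta_b-1)$ along $C_i$. Its poles have order at most 12, and they lie
on curves of bounded total degree. So $W\in K(X)$. Locally,
$W^{1/12}(dy-a\,dx)=dt$ for some first integral $t$. Then $t_y=W^{1/12}$, so
$\{t,y\}$ lies in $K(X)$, and it satisfies (2.2.1).
\end{proof}

\section{Bounds on covers of curves}

\begin{subsct}\emph{Radii and heights.}
Keep the field $k$ of \S\,2.3. For each $\nu$, work over a number field
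containing all the data. Its absolute values $|\cdot|_v$ extend the usual ones
on $\mathbf Q$. Let $d_v$ be the local degree divided by the global degree.
Call radii $r_v\in(0,1]$ \emph{admissible} if all but finitely many equal 1
and
$$\sum_v d_v\log(1/r_v)=O(h_\nu).$$
For $v$ over a prime $p$, set $\rho_v:=r_v\,p^{-1/(p-1)}$. All disks below are
open.

Suppose given, over $k$, a smooth variety, \'etale coordinates $z$ vanishing
at a point, and finitely many functions regular at that point. Then there are
admissible radii such that $z$ has an analytic inverse on the polydisk of
radius $r_v$, on which each function differs from its central value by at most
1. Indeed, after subtracting the central values and adjoining more functions,
we get a system $w=\Phi(z,w)$, where $\Phi$ is polynomial over $k$, and $\Phi$
and $\dd\Phi/\dd w$ vanish at the origin. Iteration solves it on a polydisk of
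radius $\epsilon_v\max(1,|\Phi|_v)^{-c}$. Here $c$ is a constant, and
$\epsilon_v$ is $1$ at the finite places and a constant at the infinite ones.

Recall also Cauchy's $p$-adic estimate. Suppose a system $z'=\Psi(s,z)$ is
given by power series with integral coefficients. Then the $j$th coefficient
of the solution with $z(0)=0$ becomes integral on multiplication by $j!$. So
the solution converges for $|s|_v<p^{-1/(p-1)}$, and there
$|z(s)|_v\le|s|_v$.

Let $A$ be an abelian variety of dimension $a$, with an ample line bundle
having $h^0=n$. Enlarge the number field so that $A$ is semistable. Give
$\Lie A$ the norms $\|\cdot\|_v$ defined by the N\'eron model at the finite
places, and by the Riemann form at the infinite ones. In the latter metric,
$A$ has volume $n$. So the definition of the stable Faltings height $h_F$
yields the following formula, for any basis $\xi_1,\dots,\xi_a$ of $\Lie A$;
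compare \cite{B1}:
\begin{equation}
h_F(A)+\tfrac12\log n=
\sum_v d_v\log\|\xi_1\wedge\dots\wedge\xi_a\|_v+c(a).\tag{3.1.1}
\end{equation}
Moreover, $h_F(A)$ is bounded below by a constant depending only on $a$; see
the appendix of \cite{GR}.

Finally, let $v$ be finite. If an analytic map from the disk of radius $\rho$
to $A$ sends $0$ to $0$ and has derivative $\xi$ there, then
\begin{equation}
\|\xi\|_v\le1/\rho.\tag{3.1.2}
\end{equation}
Indeed, after a finite extension and a rescaling, a slightly smaller closed
disk is the generic fiber of the formal affine line. The map then extends to
the formal completion of the N\'eron model, which has the N\'eron property for
smooth formal schemes \cite{BS}.
\end{subsct}

\begin{lemma}
Let $Y$ be a smooth projective curve over $k$. Then $n$ is moderate in each of
the following two cases.
\begin{enumerate}
\item There are maps of degree $n$ from the members of $Y$ to elliptic curves
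$E$, which factor through no nontrivial unramified cover of $E$, and under
which a nonzero regular form pulls back to a form $\alpha$ defined over $k$.
\item There are connected unramified cyclic covers $Y'\to Y$ of degree $n$,
whose function fields lie in the Picard--Vessiot fields of the members of a
linear differential equation over $k(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be the genus of $Y$, and $J$ its Jacobian. We may assume $g\ge2$ in
(1), and $g\ge1$ in (2), as otherwise $n=1$.

In (1), the pullback $E\to J$ is injective, and the principal polarization has
degree $n$ on its image. Let $A\subset J$ be the complementary abelian
subvariety. Then $\Lie A$ is the kernel of $\alpha$, and the induced
polarization on $A$ has $h^0=n$ by \cite{BL}, Corollary 12.1.5. In (2), let
$A\to J$ be the isogeny of degree $n$ that induces $Y'\to Y$. So, in both
cases, $\Lie A$ is a subspace of $\Lie J$ defined over $k$, and the induced
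polarization has $h^0=n$.

Choose general points $P_1,\dots,P_g\in Y(k)$, with local parameters
$z_1,\dots,z_g$. The Abel map $Y^g\to J$ that sends $(P_1,\dots,P_g)$ to $0$
is \'etale at that point. Let $|\xi|_v$ denote the maximum norm on $\Lie J$ in
the basis $\dd/\dd z_j$. In the coordinates $z$, the invariant vector field
with value $\xi$ is $T(z)\xi$, where the matrix $T$ is regular and defined
over $k$, and $T(0)=I$. Choose admissible radii for the entries of $T$. In
(2), write the equation as a first-order system at each $P_j$, and shrink the
radii admissibly so that its matrix is bounded by $1/r_v$ on the disk of
radius $r_v$.

Let $\xi\in\Lie A$ satisfy $|\xi|_v\le1$. We estimate $\|\xi\|_v$ in three
cases.

Suppose $v$ is infinite. Up to a constant factor, the Riemann form is dual to
the $L^2$-norm on the regular 1-forms of $Y$. So the mean value inequality on
the disks about the $P_j$ gives $\|\xi\|_v=O(1/r_v)$.

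Suppose $v$ is finite and does not divide $n$. The disk $z=s\xi$ and (3.1.2)
show that $\xi$ has norm at most $1/r_v$ in $\Lie J$. The kernel of the
polarization of $A$ is killed by $n$. So there is a homomorphism $J\to A$
whose composition with $A\to J$ is multiplication by $n$. Homomorphisms do not
increase N\'eron norms, and $|n|_v=1$. Hence $\|\xi\|_v\le1/r_v$ in $\Lie A$
too.

Suppose $v$ divides $n$. By Cauchy's estimate, the solution of $z'=T(z)\xi$
with $z(0)=0$ converges for $|s|_v<\rho_v$, and it stays in the polydisk of
radius $\rho_v$. It defines a disk in $J$, equal to $\exp(s\xi)$ near $s=0$.
In (1), this disk lies in $A$. In (2), the solutions of the linear equation
converge on the disk of radius $\rho_v$ about each $P_j$. So the rational
functions on $Y'$ become meromorphic on that disk, and $Y'\to Y$ splits over
it. The pullback of the torsor $A\to J$ to $Y^g$ is the sum of the pullbacks
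of $Y'$ from the factors. So it splits over the polydisk, and our disk lifts
to $A$. In both cases, (3.1.2) gives $\|\xi\|_v\le1/\rho_v$.

Now take a basis $\xi_j$ of $\Lie A$ over $k$. Then
$\sum_v d_v\log|\xi_j|_v=O(h_\nu)$. Combine the three estimates with (3.1.1),
Hadamard's inequality, and the lower bound on $h_F(A)$. The result is
$$\tfrac12\log n\le O(h_\nu)+g\sum_{p\mid n}\frac{\log p}{p-1}.$$
The primes $p\le4g$ contribute $O(1)$ to the last term, and the others
contribute at most $\frac14\log n$. Thus $\log n=O(h_\nu)$.
\end{proof}

\begin{theorem}
Let $Y$ be a smooth projective curve over $k$. Consider a linear differential
equation of order $l$ with coefficients in $k(Y)$. If its members have only
algebraic solutions, then their monodromy groups have moderate order.
\end{theorem}

\begin{proof}
The monodromy group $G\subset GL_l$ is the Galois group of the field generated
by the solutions. By Jordan's theorem, $G$ has an abelian subgroup of bounded
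index. The corresponding cover of $Y$ is branched only over the singular
points of the equation, so it is defined over $k$. Replacing $Y$ by this
cover, we may assume $G$ is abelian. Then $G$ is generated by $l$ elements.

At a singular point, the exponents are the roots of the indicial polynomial.
They are rational numbers and lie in $k$. So their common denominator, which
is the order of the inertia group, is moderate. There are boundedly many
singular points, so the inertia groups generate a subgroup $G_0$ of moderate
order. Finally, $G/G_0$ is a product of at most $l$ cyclic groups. Each
defines an unramified cover of $Y$, and has moderate order by Lemma 3.2(2).
\end{proof}

\section{Bounds on the degree}

\begin{theorem}
Given $n$ and $d$, there is a constant $c$ with the following property. Let
$X\subset\mathbf A^n$ be an irreducible surface over $\Qb$, cut out by
polynomials of degree at most $d$. Let $\omega$ be a polynomial $1$-form of
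degree at most $d$ whose restriction to $X$ is generically nonzero. Assume
that every coefficient of these polynomials and of $\omega$ has absolute
multiplicative Weil height at most $H$. If the foliation $\omega=0$ of $X$ has
a nonconstant rational first integral, then its general leaf has degree at
most $(2H)^c$.
\end{theorem}

\begin{proof}
Suppose not. Then, for each $\nu$, there is an example of height at most
$H_\nu$ whose general leaf has degree greater than $(2H_\nu)^\nu$. Set
$h_\nu:=\log(2H_\nu)$. These examples define a foliated surface over $k$. Over
$k$, take its projective closure, resolve the singularities of the surface,
and reduce those of the foliation by Seidenberg's theorem \cite{Br}. Choose a
very ample $L$ that remains ample when the pullback of a hyperplane is
subtracted. We are then in the setting of \S\,2.3, and $D$ is not moderate.

Take a transverse projective connection over $k$, by Theorem 2.7. For each
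$\nu$, it is the pullback of a projective connection $\psi_B$ on $B$. Let
$\Sigma\subset B$ be the set of poles of $\psi_B$. Choose a general
$\Gamma\in|L|$ over $k$. The map $\Gamma\to B$ has degree $D$, and the
pullback $\psi_\Gamma$ of $\psi_B$ is defined over $k$. Furthermore,
\begin{equation}
\Gamma\times_BB'\text{ is irreducible for every connected cover }B'\to B
\text{ unramified off }\Sigma.\tag{4.1.1}
\end{equation}
Indeed, the normalization of $X'\times_BB'$ is irreducible, since the general
fiber of $X'\to B$ is. The preimage of $\Gamma$ in it is nef and big, so
connected. This preimage is also smooth, since $\Gamma$ is transverse to the
reduced fibers over $\Sigma$.

The poles of $\psi_\Gamma$ are finitely many $k$-points, their orders are
bounded, and their exponents lie in $k$. So $\psi_B$ has no pole of order at
least 3; otherwise, the poles of $\psi_\Gamma$ would have total order greater
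than $D$.

Let $e_P$ be the ramification index of $\Gamma\to B$ at $P$. Define weights on
$B$ as follows. If every point over $b$ is a pole of $\psi_\Gamma$, set
$\beta_b:=\infty$. Otherwise, take a point $P$ over $b$ that is not a pole,
and set $\beta_b:=e_P$. In the second case, $\psi_B$ has exponent $1/\beta_b$
at $b$. Hence $\beta_b$ is well defined, and for every $P$ over $b$, the
rational number $e_P/\beta_b$ is an exponent of $\psi_\Gamma$, so is moderate.
If $b\notin\Sigma$, then each $e_P$ is itself an exponent, so is moderate.
Since $\sum e_P=D$, not all these $P$ are poles. Thus $\beta_b=1$ for
$b\notin\Sigma$.

The Riemann--Hurwitz formula now reads
$$\chi(\Gamma)=D\chi(\beta)+\sum_P\bigl(1-e_P/\beta_{f(P)}\bigr),$$
where $P$ runs over the poles of $\psi_\Gamma$. So $D\chi(\beta)$ is moderate,
and $\chi(\beta)\to0$.

First, suppose $\chi(\beta)\ne0$. By \S\,2.2, $B=\IP^1$, and the weights other
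than 1 are either $l,l'$ with $l\le l'\le\infty$, or $2,2,l$. In both cases,
$l$ is finite and $\chi(\beta)\ge1/l$. Let $\widetilde B\to B$ be the identity
in the first case, and the double cover branched at the two points of weight 2
in the second. The pullback of $\psi_B$ to $\widetilde B$ has just two poles,
say $g=0$ and $g=\infty$. They have order at most 2, and one of them has
exponent $1/l$. So this pullback is $(1-l^{-2})/(2g^2)$, the Schwarzian of
$g^{1/l}$.

Let $Y$ be the normalization of $\Gamma\times_B\widetilde B$. It is
irreducible by (4.1.1), and $Y\to\Gamma$ is branched only over poles of
$\psi_\Gamma$. So $Y$ and the pullback $\psi_Y$ of $\psi_\Gamma$ are defined
over $k$. The equation $v''+\frac12\psi_Yv=0$ has only algebraic solutions,
and $g^{1/l}$ is a ratio of two of them. By (4.1.1), this ratio has degree $l$
over $\Qb(Y)$. So $l$ is moderate by Theorem 3.3. But then
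$D\le l\cdot D\chi(\beta)$ is moderate, a contradiction.

Second, suppose $\chi(\beta)=0$. Take the cover $\widetilde B\to B$ of
\S\,2.2, and let $Y$ be the normalization of $\Gamma\times_B\widetilde B$. As
before, $Y$ is irreducible and defined over $k$, and $Y\to\widetilde B$ has
degree $D$. Let $\alpha$ be the pullback of the invariant form. Its zeros and
poles lie over the poles of $\psi_\Gamma$, and its poles are simple. So its
divisor has bounded coefficients and is supported on $k$-points. Hence a
nonzero constant multiple of $\alpha$ is defined over $k$.

If $\widetilde B$ is elliptic, then $Y\to\widetilde B$ factors through no
nontrivial unramified cover, by (4.1.1). So $D$ is moderate by Lemma 3.2(1), a
contradiction.

Otherwise, $\alpha=dg/g$, where $g$ has degree $D$ on $Y$. Let $l$ be the
greatest common divisor of the residues of $\alpha$. The residues of
$\alpha/l$ are boundedly many integers with no common factor, and their ratios
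lie in $k$. So they are moderate. Hence $D/l$ is moderate, and $\alpha/l$ is
defined over $k$. The equation $dw=(\alpha/l)\,w$ has the solution $g^{1/l}$,
which has degree $l$ over $\Qb(Y)$ by (4.1.1). So $l$ is moderate by Theorem
3.3. Thus $D$ is moderate, a final contradiction.
\end{proof}

\begin{corollary}
In {\rm(1)--(3)}, assume the coefficients are algebraic numbers of absolute
height at most $H$.
\begin{enumerate}
\item If a codimension-one foliation of\/ $\IP^n$ of degree $m$ has a
nonconstant rational first integral, then it has one of degree at most
$(2H)^{c(n,m)}$.
\item Let $P(x,y,z)$ be irreducible of degree $d$, and involve $z$. If the
solutions of $P(x,y,y')=0$ are algebraic, then the general one satisfies a
polynomial equation in $x$ and $y$ of degree at most $(2H)^{c(d)}$.
\item If a linear differential equation of order $l$, with polynomial
coefficients of degree at most $d$, has only algebraic solutions, then its
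monodromy group has order at most $(2H)^{c(l,d)}$.
\item Let $\F_t$ be a family of foliations of\/ $\IP^2$, parametrized by an
irreducible quasi-projective curve $T$ over $\Qb$, whose geometric generic
member is not integrable. Then only finitely many $t\in T(\Qb)$ of height at
most $H$ have $\F_t$ integrable.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the leaves form a pencil, whose degree is that of the general leaf. So
the case $n=2$ is immediate from Theorem 4.1. For $n>2$, restrict to a general
plane whose parametrization has roots of unity as coefficients. The section of
the general leaf is irreducible by Bertini's theorem, and the height is at
most a fixed power of $2H$.

For (2), apply Theorem 4.1 to the form $dy-z\,dx$ on the surface $P=0$. A
foliation whose leaves are all algebraic has a rational first integral. If (3)
failed, then a sequence of counterexamples would contradict Theorem 3.3.

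In (4), the members in question have first integrals of bounded degree, by
(1). Having such a first integral is a constructible condition on $t$. It
fails at the generic point, so it holds at only finitely many points.
\end{proof}

\begin{remark}
A power of $H$ is necessary in every degree $m\ge1$. Fix linear forms
$\ell_0,\dots,\ell_{m+1}$ with integer coefficients that define lines in
general position. The function
$$\ell_0^{\,n}\,\ell_1\cdots\ell_m\big/\ell_{m+1}^{\,n+m}$$
is a first integral of a foliation of $\IP^2$ of degree $m$, whose
coefficients are integers of size $O(n)$. Its general leaf has degree $n+m$.

Over a fixed number field, there are only finitely many foliations of given
degree and height, so some bound on $D$ exists trivially. There the content of
Theorem 4.1 is that the bound is polynomial. Over $\Qb$, Northcott's theorem
does not apply, and the uniformity comes from the lower bound on the Faltings
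height. For example, in the setting of Corollary 4.2(4) with
$T\subset\mathbf A^1$, only finitely many roots of unity give integrable
members.

It is natural to ask whether a bound of the same form holds for the algebraic
leaves of a plane foliation with no rational first integral. The argument
above does not decide this question, since Lemma 2.4 uses the whole pencil.
\end{remark}

\begin{thebibliography}{HLZ}

\bibitem[BL]{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties},
2nd ed., Springer, 2004.

\bibitem[BS]{BS} S. Bosch and K. Schl\"oter, \emph{N\'eron models in the
setting of formal and rigid geometry}, Math. Ann. {\bf 301} (1995), 339--362.

\bibitem[B1]{B1} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es
ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki, Exp. 795,
Ast\'erisque {\bf 237} (1996), 115--161.

\bibitem[B2]{B2} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations
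over number fields}, Publ. Math. IH\'ES {\bf 93} (2001), 161--221.

\bibitem[Br]{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA
Monographs 1, Springer, 2015.

\bibitem[Ca]{Ca} M. Carnicer, \emph{The Poincar\'e problem in the
nondicritical case}, Ann. of Math. {\bf 140} (1994), 289--294.

\bibitem[CL]{CL} D. Cerveau and A. Lins Neto, \emph{Holomorphic foliations in
$\mathbf{CP}(2)$ having an invariant algebraic curve}, Ann. Inst. Fourier
{\bf 41} (1991), 883--903.

\bibitem[Co]{Co} P. Cohen, \emph{Heights of torsion points on commutative
group varieties}, Proc. London Math. Soc. {\bf 52} (1986), 427--444.

\bibitem[EK]{EK} E. Esteves and S. Kleiman, \emph{Bounds on leaves of
foliations of the plane}, arXiv preprint, 2003.

\bibitem[GR]{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des
p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. {\bf 89}
(2014), 343--403.

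\bibitem[HLZ]{HLZ} B. Huang, K. Liu and L. Zhang, \emph{The Poincar\'e problem
for rational first integrals}, arXiv:2612.32200.

\bibitem[LN]{LN} A. Lins Neto, \emph{Some examples for the Poincar\'e and
Painlev\'e problems}, Ann. Sci. \'Ecole Norm. Sup. {\bf 35} (2002), 231--266.

\bibitem[PS]{PS} J. V. Pereira and R. Svaldi, \emph{Effective algebraic
integration in bounded genus}, Algebr. Geom. {\bf 6} (2019), 454--485.

\bibitem[P]{P} H. Poincar\'e, \emph{Sur l'int\'egration alg\'ebrique des
\'equations diff\'erentielles du premier ordre et du premier degr\'e}, Rend.
Circ. Mat. Palermo {\bf 5} (1891), 161--191.

\bibitem[W]{W} E. J. Wilczynski, \emph{Projective differential geometry of
curves and ruled surfaces}, Teubner, 1906.

\end{thebibliography}
\end{document}
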